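\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{exa}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\def\R{\mathbb R}\def\T{\mathbb T}\def\E{\mathbb E}\def\d{\mathrm d}
\def\cE{\mathcal E}\def\cK{\mathcal K}\def\sG{\mathsf G}
\def\La{\Lambda}\def\la{\lambda}\def\al{\alpha}\def\de{\delta}
\def\ep{\varepsilon}\def\om{\omega}\def\<{\langle}\def\>{\rangle}
\def\dist{\mathrm{dist}}\def\supp{\mathrm{supp}\,}

\title{\bf A Crystallization Theorem for McKean-Vlasov Diffusions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the equilibrium of a McKean-Vlasov diffusion with a radial pair potential can be a perfect crystal at positive temperature. In the plane, the potentials covered include purely repulsive, nonincreasing soft cores. At every low enough temperature, the free energy per unit volume is minimized, among densities with arbitrary periods, by one density with the symmetry of the triangular lattice and by its rigid motions only. In three dimensions the same holds with the face-centred cubic lattice, for soft cores with an attractive well and a weak repulsive bump. The result is stable under small radial perturbations of the potential. On a cubic torus of side $L$, which need not fit the lattice, every minimizer is locally close to the crystal outside a set of volume $O(L^{d-2})$.
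\end{abstract}

\section{Introduction}

The mean field limit of weakly interacting diffusions is an SDE whose drift depends on the law of its solution \cite{McK}. Dawson \cite{Daw} showed that such an equation can have several stationary distributions at low temperature. Without a confining potential, the natural state space is a flat torus $\T=\R^d/\Gamma$, and the equation reads
\begin{equation}\label{sde}
\d X_t=-|\T|\sum_{\gamma\in\Gamma}\int_{\T}\nabla W(X_t-y-\gamma)\,\mathscr L_{X_t}(\d y)\,\d t+\sqrt{2/\al}\,\d B_t .
\end{equation}
Here $W$ is a radial potential, $\al$ is the inverse temperature, and the factor $|\T|$ keeps the density of particles fixed as the torus grows. Write a law as $|\T|^{-1}f\,\d x$, so that $f$ has mean one. Stationary distributions of \eqref{sde} solve
\begin{equation}\label{fix}
f=\frac{\exp\{-\al W*f\}}{|\T|^{-1}\int_\T\exp\{-\al W*f\}\,\d x},
\end{equation}
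and are the critical points of the free energy
\begin{equation}\label{F}
F_\al(f)=\int_\T f\log f\,\d x+\frac\al2\int_\T f\,(W*f)\,\d x .
\end{equation}
The equilibrium states are the minimizers of $F_\al$. The constant $f=1$ always solves \eqref{fix}. If the Fourier transform of $W$ takes negative values and the torus is large, it stops being a minimizer when $\al$ is large \cite{GP,ChPa}. The question is what replaces it.

Bifurcation theory gives a partial answer. Branches issuing from a simple eigenvalue were constructed in \cite{Tam,CGPS}. For equations on $\R^d$, Zhang \cite{Zh} allowed a null space of higher dimension. The continuity of the transition has been studied further in \cite{HL,MR}. However, when $d\ge2$ and the torus is large, the unstable frequencies fill a spherical shell and the transition is discontinuous \cite{ChPa}. The branches near $f=1$ therefore do not identify the new phase.

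Since Kirkwood and Monroe \cite{KM}, who proposed an equation of the form \eqref{fix} as a theory of freezing, the expected answer has been a crystal. For bounded repulsive potentials, the physics literature predicts a lattice with a cluster of particles at each site \cite{LLWL}. Exact periodicity has been proved for some mean field functionals in one dimension \cite{GLL}, and for models whose minimizers are stripes \cite{DR}. At zero temperature it is known for point particles with special potentials, in the plane \cite{HR,Th} and, with a three-body term, in space \cite{FT}. High density ground states of bounded potentials are studied in \cite{Su}, and \cite{BL} surveys the subject. To our knowledge, no earlier result identifies the minimizers of \eqref{F} on arbitrarily large tori as crystals for a radial potential in dimension $d\ge2$.

In this paper we prove such a result for $d=2$ and $d=3$. No lattice is built into the potential, and the competitors have arbitrary periods. The simplest case is the following.

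\begin{exa}[Soft discs]\label{ex1}
Let $\Phi\in C^3(\R)$ be nonincreasing, with $\Phi=1$ on $(-\infty,-1]$ and $\Phi=0$ on $[0,\infty)$. Suppose that $\Phi''\ge\kappa|\Phi'|>0$ on some interval $[-s_0,0)$, where $\kappa>0$. This holds, for instance, if $\Phi(s)$ equals $s^4$ or $e^{1/s}$ there. Let $d=2$ and
\[W(x)=\Phi\big((|x|-1)/\ep\big).\]
If $\ep$ is small and $\al\ge\al_0(\ep)$, there is a density $f_\al$ whose periods form a triangular lattice and which has the following property. On every torus whose periods belong to this lattice, however large the torus is, the minimizers of $F_\al$ are exactly the rigid motions of $f_\al$ that are defined on it.
\end{exa}

The paper has two parts. Section 2 treats zero temperature, see Theorem \ref{thm0}. There an arbitrary measure is written as an average of weighted sphere packings with the same mean energy, by a random version of the merging argument of Motzkin and Straus \cite{MS}. The packings are analysed with Voronoi cells, as in \cite{FTo}, and with a separation into defects and elastic terms, as in \cite{Th,FT}. Section 3 treats positive temperature and contains the main result, Theorem \ref{main}. The difficulty there is that no error proportional to the volume is allowed, since even an exponentially small one would permit defects on a large torus. We show that every thermal correction cancels, is quadratic in the strain, or is located at a defect. Two geometric lemmas are proved in the Appendix.

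\medskip
\noindent{\bf Notation:}\\
$\bullet$ $\La$ is the triangular lattice if $d=2$ and the face-centred cubic (fcc) lattice if $d=3$, with minimal distance $1$. The set $\La_1$ of its unit vectors has $z=6$ or $z=12$ elements. The Voronoi cell of $0$ is $V$. It lies in the closed ball of radius $1/\sqrt2$ and has volume $v=\sqrt3/2$ or $v=1/\sqrt2$. The point group $\sG=\{O\in O(d):O\La=\La\}$ is transitive on $\La_1$.\\
$\bullet$ The Delaunay cells of $\La$ are regular triangles, or regular tetrahedra and octahedra. The \emph{patch} $P\subset\La$ is the set of vertices of the Delaunay cells that meet the open ball $B_{10}$. An \emph{edge} of $P$ is a pair of its points at distance $1$.\\
$\bullet$ Objects on $\T$ are identified with their periodic lifts to $\R^d$. Convolutions are taken on $\R^d$, and sums over sites run over one period. We put $\<\om,\om'\>_W=\int W*\om'\,\d\om$, where the integral is over $\T$, or over $\R^d$ for compactly supported measures.\\
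$\bullet$ $Q$ denotes an isometry of $\R^d$. The constants $c,C>0$ never depend on the torus.

\section{Ground states}

Let $\bar W\in C^3(\R^d)$ be radial. We also write it as a function of $r=|x|$, and put $w=\bar W(1)$ and $\tau=1+zw$. The following conditions depend on two constants $c_0,\ep>0$.

\begin{description}
\item{\bf Assumption (H)}
\item{(H1)} $\bar W=1$ on $[0,1-\ep]$.
\item{(H2)} $\tau>0$, $\bar W'(1)=-d\tau/z$, and
\[\bar W(1+s)\ge w+\bar W'(1)s+\frac{c_0s^2}{\ep+|s|},\qquad |s|\le \tfrac1{10}.\]
\item{(H3)} If $d=2$, then $\bar W\ge0$, and $\bar W=0$ on $[1+\ep,\infty)$.\\
If $d=3$, then $\tau\le\ep$, $\bar W=0$ on $[1+\ep,1.5]\cup[1.7,\infty)$, $\bar W\ge0$ on $[1.5,1.7]$, and $\bar W\ge c_0$ on $[1.62,1.65]$.
\end{description}
The value of $\bar W'(1)$ only fixes the unit of length: it says that the spacing $1$ is stationary for the lattice energy. Put $\bar m=1/\tau$ and $\bar p=\bar m/(2v)$. For a finite measure $\om\geq 0$ on $\T$, let
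\[\cE(\om)=\tfrac12\<\om,\om\>_{\bar W}-\om(\T)+\bar p\,|\T| .\]
This functional vanishes on the set of perfect crystals
\[\cK=\Big\{\bar m\sum_{\la\in\La}\de_{Q\la}:\ Q\text{ an isometry}\Big\}.\]
We metrize vague convergence by $\sum_k2^{-k}\min\{1,|\int\varphi_k\,\d(\om-\om')|\}$, for a suitable sequence of compactly supported Lipschitz functions $\varphi_k$. The set $\cK$ is compact. Let $\Delta(x;\om)$ be the distance from the shifted measure $\om(x+\cdot)$ to $\cK$.

We call $\om=\sum_im_i\de_{x_i}$ \emph{separated} if $m_i>0$ and its sites are more than $1-\ep$ apart. The deviation at a site is then
\[t_i=|m_i-\bar m|+\min\Big\{1,\ \min_{O\in O(d)}\dist_H\big(\{x_j-x_i:0<|x_j-x_i|\le1.1\},\,O\La_1\big)\Big\},\]
where $\dist_H$ is the Hausdorff distance, taken to be infinite if one set is empty.

\begin{thm}\label{thm0}
For every $c_0>0$ there is $\ep_0>0$ such that, if {\bf(H)} holds with $\ep\le\ep_0$, the following hold on every torus whose periods are longer than $4$.

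{\rm(1)} For separated $\om$,
\begin{equation}\label{sep}
\cE(\om)\ge c\Big(\sum_it_i^2+\big|\{x\in\T:\dist(x,\supp\om)>1\}\big|\Big).
\end{equation}

{\rm(2)} $\cE(\om)\ge0$ for every $\om$. For all $\de,M>0$ there is $c(\de,M)>0$ such that, if $\om$ gives mass at most $M$ to each unit ball, then
\begin{equation}\label{peierls}
\cE(\om)\ge c(\de,M)\,\big|\{x\in\T:\Delta(x;\om)\ge\de\}\big| .
\end{equation}
\end{thm}

We give one example in each dimension.

\begin{exa}\label{ex2}
A dilate of the potential $W$ of Example \ref{ex1} satisfies {\bf(H)}, with $2\ep$ in place of $\ep$ and with $c_0$ independent of $\ep$.
\end{exa}
\begin{proof}
The function $3a|W'(a)|-1-6W(a)$ is negative at $a=1$ and, for small $\ep$, positive at $a=1-\ep s_0/2$. Let $a$ be a zero between these points, and put $\bar W(r)=W(ar)$. Only the inequality in (H2) needs proof. Convexity gives $W(a)\le\ep|W'(a)|$, so $\frac13\le|W'(a)|\le\frac12$. On $[1-\ep s_0,\infty)$ we have $|W'|'\le-(\kappa/\ep)|W'|$. Integrating twice from $a$ gives
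\[W(a+s)-W(a)-W'(a)s\ge cs^2/(\ep+|s|)\]
when $a+s$ is in this half-line. To the left of it, $W(a+s)\ge\Phi(-s_0)>0$ if $|s|\le\ep$, and $W(a+s)=1$ if $|s|\ge\ep$. The inequality is then immediate for $|s|\le\frac1{10}$.
\end{proof}

\begin{exa}\label{ex3}
Let $d=3$. Let $\Psi$ be smooth, equal to $1$ on $(-\infty,-1]$ and to $0$ on $[1,\infty)$. Suppose that its minimum is $-\frac1{12}$, attained only at $0$, and that $\Psi''(0)>0$. Let $\chi$ be a smooth cutoff supported in $(-1,1)$ and equal to $1$ near $0$. Let $\beta\ge0$ be smooth, supported in $[1.5,1.7]$ and positive on $[1.62,1.65]$. Put
\[\bar W(r)=\Psi\Big(\frac{r-1}\ep\Big)+\ep\Big(\frac1{12}-\frac{r-1}4\Big)\chi\Big(\frac{r-1}\ep\Big)+\beta(r).\]
Then $\tau=\ep$, and $\bar W(1+s)$ exceeds its tangent at $s=0$ by at least $c\min\{1,s^2/\ep^2\}$. So {\bf(H)} holds for small $\ep$, with $c_0$ independent of $\ep$. The bump $\beta$ may be arbitrarily weak. Its role is to exclude hexagonal close packing.
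\end{exa}

\subsection{Proof of Theorem \ref{thm0}(1)}

Let $\om$ be separated and nonzero; the case $\om=0$ is trivial. Let $V_i$ be the Voronoi cells of its sites, and put $u_i=\tau m_i$ and $\bar W_{ij}=\bar W(x_i-x_j)$. Two sites form a \emph{bond}, written $i\sim j$, if their distance is at most $1.1$ for $d=2$, or at most $1+\ep$ for $d=3$. Put $s_{ij}=|x_i-x_j|-1$, and let $n_i$ be the number of bonds at $i$.

For small $\ep$ we have $n_i\le z$. In the plane, two bonds at a site make an angle larger than $2\pi/7$. In space, the bound follows by compactness from the fact that a ball touches at most twelve others in a packing \cite{SW}.

Writing $2m_im_j=m_i^2+m_j^2-(m_i-m_j)^2$ on each bond, we obtain
\begin{equation}\label{id}
\begin{split}
\tau\cE(\om)=\sum_i\Big\{&\frac{(u_i-1)^2}2+\frac12\Big(\frac{|V_i|}v-1\Big)-\frac w{2\tau}(z-n_i)u_i^2\\
&-\frac w{4\tau}\sum_{j\sim i}(u_i-u_j)^2+\frac1{2\tau}\sum_{j\ne i}u_iu_j\big(\bar W_{ij}-w1_{j\sim i}\big)\Big\}.
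\end{split}
\end{equation}
We will bound this below by $\sum_ie_i$, where each $e_i$ satisfies one of
\[{\rm(A)}\quad e_i\ge c\big(|V_i|+(u_i-1)^2\big),\qquad\qquad{\rm(B)}\quad V_i\subset B(x_i,1)\ \text{ and }\ e_i\ge ct_i^2 .\]
Since $|V_i|$ is bounded below, this proves \eqref{sep}. In this subsection the constants $C$ do not depend on $\ep$, which is chosen last.

\medskip
\noindent{\bf The case $d=2$.} Taking $s=\ep$ in (H2) shows that $0\le w\le\ep$. Define $e_i$ as the $i$-th summand in \eqref{id}, with its first term replaced by
\[\tfrac14(u_i-1)^2+\tfrac1{24}\sum_{j\sim i}(u_j-1)^2 .\]
Since every site has at most six bonds, $\tau\cE\ge\sum_ie_i$. Put $A_i=\frac15(u_i-1)^2+\frac1{25}\sum_{j\sim i}(u_j-1)^2$. As $\bar W\ge0$, we have
\[e_i\ge A_i+\tfrac12(|V_i|/v-1)-C\ep .\]
Fix a small $\de>0$. By Lemma \ref{vor}, $|V_i|\ge(1-\ep)^2v$. By the same lemma, for $\ep$ small in terms of $\de$, (A) holds unless all of the following are true:
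the site has six bonds; its neighbours are within $\de$ of a regular unit hexagon centred at $x_i$; they alone determine $V_i$; and $u_i$ and the neighbouring $u_j$ are within $\de$ of $1$.

In that case, number the neighbours cyclically and write $s_j=s_{ij}$. Let $\theta_j$ be the angle between the bonds $j$ and $j+1$. Cutting $V_i$ into six quadrilaterals gives
\[|V_i|=\frac14\sum_j\Big[(1+s_j)(1+s_{j+1})\tan\frac{\theta_j}2-\frac12(s_j-s_{j+1})^2\cot\theta_j\Big].\]
The tangent is strictly convex near $\pi/6$, and $\sum_j\theta_j=2\pi$. Hence
\[|V_i|/v\ge1+\tfrac13\sum_js_j+c\sum_j(\theta_j-\pi/3)^2-C\sum_js_j^2 .\]
We add the lower bound (H2), in which $\bar W'(1)/(2\tau)=-\frac16$. For $\ep\le\de$ this gives
\[e_i\ge A_i+c\sum_j(\theta_j-\pi/3)^2+\sum_j\Big[\frac16(1-u_iu_j)s_j+\Big(\frac{c_0}{8\de}-C\Big)s_j^2\Big].\]
The mixed terms are at least $-\frac12A_i-C\sum_js_j^2$. So (B) holds if $\de$ is small in terms of $c_0$.

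\medskip
\noindent{\bf The case $d=3$.} Now $-w=(1-\tau)/12\ge\frac1{13}$ and $\bar W'(1)=-\tau/4$. Put
\[R_{ij}=\bar W_{ij}-(w-\tau s_{ij}/4)1_{j\sim i}.\]
Then $R_{ij}\ge c_0s_{ij}^2/(2\ep)$ on bonds, and $R_{ij}=\bar W_{ij}\ge0$ on all other pairs. Define
\[\Pi_i=\frac{|w|}2(12-n_i)u_i^2+\frac{|w|}4\sum_{j\sim i}(u_i-u_j)^2+\frac12\sum_{j\ne i}u_iu_jR_{ij}\ge0,\qquad S_i=\sum_{|x_j-x_i|\le 2N}\Pi_j ,\]
where $N$ is fixed below. We have $\sum_iS_i\le C_N\sum_i\Pi_i$ and $\tau\le\ep$. So \eqref{id} gives $\tau\cE\ge\sum_ie_i$ with
\[e_i=\frac{(u_i-1)^2}2+\frac12\Big(\frac{|V_i|}v-1\Big)-\frac18\sum_{j\sim i}u_iu_js_{ij}+\frac{S_i}{C_N\ep}.\]
The third term is at most $C\ep(1+(u_i-1)^2+S_i)$ in absolute value. Also $V_i$ contains a ball of diameter $1-\ep$, so $|V_i|/v\ge0.73$. It follows that (A) holds if $u_i\le\frac25$, because then $\frac12(u_i-1)^2\ge0.18>0.135$. For any fixed $\sigma>0$ and small $\ep$, (A) also holds if $S_i\ge\sigma$.

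Suppose now that $u_i>\frac25$ and $S_i<\sigma$, with $\sigma$ small in terms of $N$ and $c_0$. Consider the sites joined to $i$ by at most $N$ bonds. The three terms of $\Pi_j$ show that they all have $u_j\ge\frac15$, that they all have twelve bonds, and that no two of them are at a distance in $[1.62,1.65]$.

We claim that, if $N$ is large and $\ep$ is small, the sites in $B(x_i,20)$ are as close as we wish to a piece of an isometric copy of $\La$. Otherwise a subsequence of counterexamples converges to a packing in which every ball touches twelve others, and in which the distance $\sqrt{8/3}\approx1.633$ does not occur. We use the following theorem \cite{Ha,BS}: \emph{in a packing of congruent balls in $\R^3$ in which every ball touches twelve others, the twelve neighbours of each ball form the fcc or the hcp pattern.} The hcp pattern contains two points at distance $\sqrt{8/3}$. So all patterns are fcc, and the limit is a copy of $\La$ by Lemma \ref{rig}(1). There is no room for further sites, and the claim follows.

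Label the sites near $x_i$ as $(x_\la)_{\la\in P}$, and put $\ell_i=\min_Q\max_{\la\in P}|x_\la-Q\la|$. Each edge of $P$ is a bond, because each site has twelve bonds. By Lemma \ref{rig}(2) and the lower bound on $R_{ij}$, we get $\ell_i^2\le C\ep S_i$.

Next we expand $|V_i|$. Each face of $V$ has area $v/2$ and centroid $\la/2$, where $\la\in\La_1$. If the neighbour $\la$ moves by $\phi$, the point $\xi$ of this face moves in the normal direction by $(\la-\xi)\cdot\phi+O(|\phi|^2)$. Neighbourhoods of the edges and vertices of $V$ contribute $O(\ell_i^2)$. Thus
\[|V_i|/v=1+\tfrac14\sum_{j\sim i}s_{ij}+O(\ell_i^2),\]
and
\[e_i\ge\frac{(u_i-1)^2}2+\frac18\sum_{j\sim i}(1-u_iu_j)s_{ij}-C\ep S_i+\frac{S_i}{C_N\ep}.\]
We have $|s_{ij}|\le\min\{\ep,C\sqrt{\ep S_i}\}$ and $|u_i-u_j|\le C\sqrt{S_i}$. So the second term is at most $C\sqrt\ep\,((u_i-1)^2+S_i)$ in absolute value. Hence $e_i\ge\frac14(u_i-1)^2+S_i$, which gives (B). \qed

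\subsection{Proof of Theorem \ref{thm0}(2)}

From now on $\bar W$ is fixed, and constants may depend on it.

\begin{lem}\label{merge}
Let $\om$ be a finite measure on a torus as in Theorem \ref{thm0}, or a compactly supported finite measure on $\R^d$. There is a random separated measure $\om'$, carried by $\supp\om$, such that
\[\E\,\om'=\om,\qquad \E\<\om',\om'\>_{\bar W}=\<\om,\om\>_{\bar W}.\]
An atom of $\om$ at distance more than $1-\ep$ from the rest of $\supp\om$ is an atom of $\om'$ with the same mass.
\end{lem}
\begin{proof}
Let $A$ be a set of diameter at most $1-\ep$ and positive mass. Move all its mass to one random point, with law $\om|_A/\om(A)$. This preserves the mean of the measure, and hence the mean interaction of $A$ with its complement. By (H1) it does not change the self-interaction $\om(A)^2$. Apply this step to each set of a fine finite partition. Then apply it to any pair of atoms at distance at most $1-\ep$, as long as such a pair exists. Each of the latter steps removes an atom, so the procedure stops.
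\end{proof}

\begin{lem}\label{U0}
{\rm(1)} For compactly supported $\om$, we have $\<\om,\om\>_{\bar W}\ge c\sum_K\om(K)^2$, where $K$ runs over a grid of unit cubes.

{\rm(2)} The function $\bar U=\bar m\sum_{\la\in\La}\bar W(\cdot-\la)$ equals $1$ on $\La$, and $\bar U(x)-1\ge c\,\dist(x,\La)^2$.
\end{lem}
\begin{proof}
(1) If $d=3$, (H2) gives $\min\bar W\ge w-\tau^2\ep/(32c_0)$, so $1+12\min\bar W\ge\tau/2$. Negative interactions occur only on bonds. Hence in both dimensions $\<\om,\om\>_{\bar W}\ge c\sum m_i^2$ for separated $\om$. The general case follows from Lemma \ref{merge} and Jensen's inequality.

(2) Clearly $\bar U(0)=\bar m\tau=1$. Let $x\in V$, and put $s_\la=|x-\la|-1$ for $\la\in\La_1$. If $|x|\le4\ep$, then $|\sum s_\la|\le C|x|^2$ and $\sum s_\la^2\ge c|x|^2$, with absolute constants. So (H2) gives $\tau\bar U(x)\ge\tau+|x|^2$ for small $\ep$.

If $|x|>4\ep$, choose $\la\in\La_1$ with $x\cdot\la\ge|x|/\sqrt2$. Then
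\[|x-\la|^2\le1-|x|/\sqrt2\le(1-\ep)^2,\]
so both $0$ and $\la$ contribute $1$ to $\tau\bar U(x)$. If $d=2$, this gives $\tau\bar U(x)\ge2$, while $\tau\le1+6\ep$. If $d=3$, at most twelve lattice points contribute negatively, each by at most $\frac1{12}$. So $\tau\bar U(x)\ge1$, while $\tau\le\ep$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm0}(2)]
With $\om'$ from Lemma \ref{merge}, we have $\cE(\om)=\E\,\cE(\om')\ge0$.

Suppose that unit balls have mass at most $M$. Put $U=\bar W*\om$ and $\varphi=s(U-1)_+$, where $s=s(M)>0$ is small. Then $\varphi\le1$ and $\<\varphi\om,\varphi\om\>_{\bar W}\le C\int\varphi^2\d\om$. Hence
\[0\le\cE((1-\varphi)\om)\le\cE(\om)-(s-Cs^2)\int(U-1)_+^2\,\d\om .\]
Together with \eqref{sep}, this shows that the measure
\[\zeta=(U-1)_+^2\,\om+\E\Big[\sum_it_i(\om')^2\de_{x_i}+1_{\{\dist(x,\supp\om')>1\}}\d x\Big]\]
has total mass at most $C\cE(\om)$. It is enough to find $n=n(\de,M)$ such that $\zeta(B(x,n))\le1/n$ implies $\Delta(x;\om)<\de$. Indeed, Markov's inequality then gives \eqref{peierls}.

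If there is no such $n$, we obtain a sequence $\om_n$ with $\Delta(0;\om_n)\ge\de$ and $\zeta_n(B_n)\to0$. The local masses of $\om_n'$ are bounded in $L^2$. So along a subsequence $\om'_n$ converges in law to a random measure $\om'_\infty$, and $\om_n\to\om_\infty=\E\,\om'_\infty$. Almost surely $\om'_\infty$ is nonzero and has $t_i=0$ at every site. Hence $\om'_\infty\in\cK$ by Lemma \ref{rig}(1). Moreover,
\[\E\,[\bar W*\om'_\infty(x)]=\bar W*\om_\infty(x)\le1\qquad\text{for $\om_\infty$-almost every }x.\]
By Lemma \ref{U0}(2) and Fubini's theorem, $\om_\infty$ is almost surely carried by the crystal $\supp\om'_\infty$. Fix one crystal with this property. Since $\om_\infty=\E\,\om'_\infty$, the random crystal is almost surely contained in the fixed one, and so equals it. Thus $\om_\infty\in\cK$, a contradiction.
\end{proof}

\section{Crystallization}

Throughout this section $\bar W$ satisfies {\bf(H)} with $\ep\le\ep_0$. The potential $W\in C^3(\R^d)$ is radial and supported in $B_2$.

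\subsection{Main result}

\begin{thm}\label{main}
There are $\eta_0,\al_0>0$ such that, if $\|W-\bar W\|_{C^3}\le\eta_0$ and $\al\ge\al_0$, there exist $a_\al>0$ and a $\sG$-invariant solution $f_\al$ of \eqref{fix} with the following properties.

{\rm(1)} The group of periods of $f_\al$ is exactly $a_\al\La$. As $\al\to\infty$ and $W\to\bar W$, we have $a_\al\to1$ and $f_\al\to v\sum_{\la\in\La}\de_\la$.

{\rm(2)} Let $e_\al$ be the free energy of $f_\al$ per unit volume. On every flat torus $\T$, every density $f$ of mean one satisfies
\[F_\al(f)\ge e_\al|\T| .\]
Equality holds if and only if $f=f_\al\circ Q$ for an isometry $Q$.

{\rm(3)} For all $R,t>0$ there is $C=C(W,\al,R,t)$ with the following property. If $L$ is large and $f$ minimizes $F_\al$ on $\T=\R^d/L\mathbb Z^d$, then
\[\Big|\Big\{x\in\T:\ \inf_Q\|f-f_\al\circ Q\|_{L^1(B(x,R))}>t\Big\}\Big|\le CL^{d-2}.\]
\end{thm}

The assertion of Example \ref{ex1} follows from Example \ref{ex2} by a change of the unit of length. Example \ref{ex3} gives an open set of radial potentials in $\R^3$ whose equilibrium is an fcc crystal. In the plane, (3) says that the defects occupy a bounded area, whatever the size of the torus.

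\begin{rem}
The theorem concerns the mean field free energy, so it does not conflict with the absence of translational order in planar systems with short-range interactions. It does not locate the melting temperature. It also does not cover the discontinuous step potential or potentials of infinite range.
\end{rem}

\subsection{The reference crystal}

We first let the mass vary. For $T>0$ and $\rho\ge0$ on $\T$, put
\[G(\rho)=T\int_\T\rho(\log\rho-1)\,\d x+\tfrac12\<\rho,\rho\>_W-\int_\T\rho\,\d x .\]
Let $\eta=T+\|W-\bar W\|_{C^3}$. We write $o(1)$ for quantities that tend to zero with $\eta$, uniformly in the torus and in the solution considered. Constants do not depend on $\eta$ unless this is stated.

For small $\eta$, Lemma \ref{U0}(1) also holds for $W$. So $G$ has a minimizer on every torus, by the direct method. Minimizers solve
\begin{equation}\label{EL}
T\log\rho+W*\rho=\mu
\end{equation}
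with $\mu=1$, and minimizers with prescribed mass solve it with some constant $\mu$. Put $\bar\varrho=\bar m/v$ and $\mu_0=2+\bar\varrho\,|\int\bar W|+1/\bar\varrho$. A \emph{solution} will mean a periodic solution of \eqref{EL} with $\mu\le\mu_0$.

\begin{lem}\label{mass}
For small $\eta$, every solution gives mass at most $C$ to each unit ball.
\end{lem}
\begin{proof}
Let $K_n$ be the cube of side $6n$ centred at a given point. Let $S_n=\sum\rho(K)^2$, summed over the unit cubes of a grid that tiles $K_n$. Multiplying \eqref{EL} by $\rho$ and integrating gives
\[\int_{K_n}\rho\,(W*\rho)\,\d x\le\mu_0\rho(K_n)+|K_n|.\]
By Lemma \ref{U0}(1), the left side is at least $cS_n-C(S_{n+1}-S_{n-1})$. Hence $S_n\le C(S_{n+1}-S_{n-1})+Cn^d$, and so $S_{n-1}\le\theta S_{n+1}+Cn^d$ with $\theta<1$. By periodicity $S_n$ grows polynomially, so iteration gives $S_1\le C$.
\end{proof}

By Lemma \ref{U0}(2), we can fix $r_1,c_1>0$ such that $\bar U$ is uniformly convex on $B_{r_1}$ and $\bar U\ge1+2c_1$ outside $\La+B_{r_1/2}$. A \emph{centre} of a solution $\rho$ is a local minimum point of $W*\rho$ at which $W*\rho<1+c_1$. Where $W*\rho$ is close in $C^2$ to a rigid copy of $\bar U$, there is exactly one centre near each lattice point, and there are no others.

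Let $-p$ be the minimum of $G(\rho)$ per unit volume over all $a\in[0.9,1.1]$ and all $a\La$-periodic, $\sG$-invariant densities $\rho$. It is attained by a pair $(a,\rho_*)$. The density $\rho_*$ solves \eqref{EL} with $\mu=1$, since $\exp\{(1-W*\rho_*)/T\}$ has the same symmetries as $\rho_*$.

\begin{lem}\label{ref}
As $\eta\to0$, we have $a\to1$ and $p\to\bar p$. After a translation that preserves $\sG$-invariance, the centres of $\rho_*$ are the points of $a\La$, and $\rho_*\to\bar m\sum_\la\de_\la$.
\end{lem}
\begin{proof}
Spreading the mass $\bar m$ uniformly over each ball $B(\la,\sqrt T)$ shows that $-p\le-\bar p+o(1)$. Work on $\T=\R^d/10a\La$. By Lemma \ref{mass} and $\rho(\log\rho-1)\ge-1$, we have
\[G(\rho_*)\ge\cE(\rho_*)-\bar p|\T|-o(1).\]
Thus $p\to\bar p$ and $\cE(\rho_*)\to0$. By \eqref{peierls}, every limit point of $\rho_*$ lies in $\cK$. Such a limit is $a_\infty\La$-periodic for some $a_\infty\in[0.9,1.1]$. This forces $a_\infty=1$, and its support is a translate of $\La$. So for small $\eta$, $\rho_*$ has exactly one centre modulo $a\La$. This centre is fixed by $\sG$ modulo $a\La$, and moving it to the origin preserves $\sG$-invariance.
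\end{proof}

We write $U_*=W*\rho_*$ and $m_*=\int_{aV}\rho_*$, so that $m_*\to\bar m$. We also put $\nu_*(\xi)=a^d\rho_*(a\xi)/m_*$, which is a probability density on $V$.

\subsection{Cells and their shapes}

Let $\rho$ be a solution on a torus whose periods are longer than $8$, and let $U=W*\rho$. Fix $\de'>0$, small in terms of $\bar W$; in particular $\de'<\ep/10$. Then fix $\de>0$, small in terms of $\de'$. Call $x$ \emph{good} if $\Delta(x;\rho)<\de$. Let $b$ be the volume of the set of points of $\T$ that are not good.

Let $\eta$ be small and $x$ good. On $B(x,200)$, the function $U$ is close in $C^2$ to $\bar U\circ Q^{-1}$ for some $Q$. So the centres in $B(x,150)$ can be labelled $x_\la$, $\la\in\La$, in such a way that $|x_\la-Q\la|\le\de'$ and
\begin{equation}\label{quad}
U(x')-U(x_\la)\ge c|x'-x_\la|^2\qquad\text{for }|x'-x_\la|\le0.8 .
\end{equation}
Every set between $B(x_\la,\frac14)$ and $B(x_\la,0.8)$ has mass within $\de'$ of $\bar m$.

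Let $I$ index the centres at distance less than $2$ from a good point. For $i\in I$, a \emph{chart} at $i$ is such a labelling $(x_\la)_{|\la|\le100}$ with $x_0=x_i$. A change of labels between two overlapping charts preserves the distances in $\La$, because these form a discrete set. It is therefore given by a lattice translation and an element of $\sG$.

Take a periodic triangulation with vertex set $\La$ that refines the Delaunay cells. Let $\psi$ be the average over $\sG$ of its hat function at $0$. Then $\psi$ is Lipschitz, $\sG$-invariant and supported in $B_2$. Also $\psi(\la)=1_{\la=0}$ on $\La$, and the translates of $\psi$ reproduce affine functions. In a chart, put
\[y(\xi)=\sum_\la\psi(\xi-\la)\,x_\la,\qquad J=|\det\nabla y| .\]
The map $y$ is $C\de'$-close to an isometry in Lipschitz norm, so it is bi-Lipschitz. Define
\[C_i=y(V),\qquad m_i=\int_{C_i}\rho\,\d x,\qquad \nu_i=m_i^{-1}J\cdot(\rho\circ y)\ \text{ on }V .\]
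By the symmetry of $\psi$, the cell $C_i$ does not depend on the chart, and $y(\la+V)$ is the cell of $x_\la$. We write $m_\la$ for its mass. The cells have disjoint interiors. They cover every point within distance $1$ of a good point.

Let $Z=\T\setminus\bigcup_{i\in I}C_i$. Call $i\in I$ \emph{inner} if all centres within distance $30$ of $x_i$ belong to $I$. Around a point of $Z$, and around a centre not in $I$, a unit ball contains no good point. With Lemma \ref{mass}, this gives
\begin{equation}\label{count}
|Z|+\rho(Z)+\#\{i\in I:\ i\text{ is not inner}\}\le Cb .
\end{equation}
We measure the deviation of the lattice and of the shape of a cell by
\[q_i=\min_Q\max_{\la\in P}|x_\la-Q(a\la)|+\max_{\la\in P}|m_\la-m_*|,\qquad D_i=\int_V(|\xi|+\sqrt T)\,|\nu_i-\nu_*|\,\d\xi .\]
Both are independent of the chart. Put
\[\mathcal N=b+\sum_{i\text{ inner}}q_i^2 .\]

\begin{lem}\label{shape}
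For small $\eta$, the densities $\nu_i$ and $\nu_*$ are at most $CT^{-d/2}e^{-c|\xi|^2/T}$. Moreover $D_i\le C\sqrt T$ for all $i\in I$, and
\[\sum_{i\in I}D_i^2\le CT\mathcal N .\]
\end{lem}
\begin{proof}
By \eqref{EL}, $\nu_*\propto e^{k_0}$ and $\nu_i\propto e^{k_1}$, where
\[k_0=-\frac{U_*(a\xi)-U_*(0)}T,\qquad k_1=\log\frac J{a^d}-\frac{U(y(\xi))-U(x_i)}T .\]
By \eqref{quad}, both functions lie between $-C-C|\xi|^2/T$ and $C-c|\xi|^2/T$. This gives the Gaussian bound, for every $\nu^s\propto e^{(1-s)k_0+sk_1}$ with $s\in[0,1]$. It also gives $D_i\le C\sqrt T$.

Let $i$ be inner. After an isometry, $x_0=0$ and $|x_\la-a\la|\le2q_i$ on $P$. Then $y(\xi)-a\xi$ vanishes at $0$ and has Lipschitz constant at most $Cq_i$ on $B_7$. On $B_1$ we have
\[U(x)=\sum_{|\la|\le5}m_\la\int_VW(x-y(\la+\xi))\,\nu_\la(\xi)\,\d\xi .\]
The same formula with $m_*$, $a(\la+\xi)$ and $\nu_*$ gives $U_*$. Each $\nu_\la-\nu_*$ has integral zero, and $W\in C^3$. Hence
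\[\|U-U_*\|_{C^2(B_1)}\le CA,\qquad A=q_i+\sum_{|\la|\le5}D_\la .\]
Both $\nabla U$ and $\nabla U_*$ vanish at $0$. It follows that $|k_1-k_0|\le CA(1+|\xi|^2/T)$, and so $|\partial_s\nu^s|\le CA(1+|\xi|^2/T)\nu^s$. Integrating gives $D_i\le C\sqrt T\,A$.

Square this and sum over inner $i$. The other sites contribute at most $CTb$, by \eqref{count}. For small $T$ the terms $D_\la^2$ on the right are absorbed by the left side.
\end{proof}

\subsection{The free energy controls strain and defects}

\begin{prp}\label{key}
For small $\eta$, every solution on a torus whose periods are longer than $8$ satisfies
\[G(\rho)+p|\T|\ge c\,\mathcal N .\]
\end{prp}

\begin{proof}
We replace the shape of each cell first by the reference shape and then by a point mass. We show that the total error is $o(1)\mathcal N$.

\medskip
\noindent\emph{Step 1: the reference shape.} Let $\hat\rho$ equal $\rho$ on $Z$, and let it equal the image of $m_i\nu_*$ under $y$ on each $C_i$. Since $\nu_*$ is $\sG$-invariant, this does not depend on the charts. The densities $\rho$ and $\hat\rho$ give the same mass to each cell. Hence
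\[G(\rho)-G(\hat\rho)=T\int\rho\log\frac\rho{\hat\rho}+\int(T\log\hat\rho+W*\hat\rho)(\rho-\hat\rho)+\frac12\<\rho-\hat\rho,\rho-\hat\rho\>_W .\]
The first term is nonnegative.

In the last term, the cells $0$ and $\la$ of a chart contribute the integral of $W(y(\xi)-y(\la+\xi'))$ against two densities of integral zero. We may subtract the values at $\xi=0$ and at $\xi'=0$ and add back the value at $\xi=\xi'=0$. What remains is $O(|\xi||\xi'|)$. So the last term is at least $-C\sum_iD_i^2$.

For the middle term, on $C_i$ we have
\[(T\log\hat\rho+W*\hat\rho)(y(\xi))=\text{const}-T\log(J/a^d)+\big[(W*\hat\rho)(y(\xi))-U_*(a\xi)\big].\]
If $i$ is inner, then $|\log(J/a^d)|\le Cq_i$, and the bracket has Lipschitz constant at most $Cq_i$. So this cell contributes at least $-Cq_iD_i$. Any other cell contributes at least $-CD_i\ge-C\sqrt T$. By Lemma \ref{shape} and \eqref{count},
\begin{equation}\label{s1}
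G(\rho)\ge G(\hat\rho)-C\sqrt T\,\mathcal N .
\end{equation}

\noindent\emph{Step 2: point masses.} Let $\om$ be the image of the measure
\[\frac{\bar m}{m_*}\Big(1_Z\,\rho+\sum_{i\in I}m_i\de_{x_i}\Big)\]
under $x\mapsto x/a$. It is a measure on the torus $\T/a$. Split $G(\hat\rho)+p|\T|$ and $\cE(\om)$ into the contributions of $Z$ and of the cells. Each interaction is shared equally between its two ends.

The potentials $W*\hat\rho$ and $(\bar W*\om)(\cdot/a)$ are uniformly Lipschitz and differ by $o(1)$, by Lemmas \ref{mass}--\ref{shape}. The entropy term of a set is at least $-T$ times its volume. So by \eqref{count}, the set $Z$ and the cells that are not inner contribute at least $-o(1)b$ to the difference $G(\hat\rho)+p|\T|-\cE(\om)$.

An inner cell contributes $h=g-\bar g$, evaluated at the data $(x_\la,m_\la)_{\la\in P}$ of its chart. Here, with $\tilde m_\la=\bar mm_\la/m_*$,
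\begin{align*}
g={}&Tm_0\int_V\nu_*\Big(\log\frac{m_0\nu_*}J-1\Big)-m_0+p\int_VJ\\
&+\frac12\sum_{|\la|\le5}m_0m_\la\int_V\int_VW\big(y(\xi)-y(\la+\xi')\big)\nu_*(\xi)\nu_*(\xi')\,\d\xi\,\d\xi',\\
\bar g={}&\frac12\sum_{|\la|\le5}\tilde m_0\tilde m_\la\bar W\Big(\frac{x_0-x_\la}a\Big)-\tilde m_0+\frac{\bar p}{a^d}\int_VJ .
\end{align*}
The function $h$ is invariant under isometries of the positions and under relabelling by $\sG$. It has two further properties.

(a) Its $C^2$ norm is $o(1)$ in a fixed neighbourhood of the reference point $(a\la,m_*)_{\la\in P}$. Indeed, $y$ is linear in the positions with $y(\la)=x_\la$, and $\int|\xi|\nu_*\le C\sqrt T$. Also $T\int\nu_*\log\nu_*=o(1)$, and $(a,m_*,p,W)\to(1,\bar m,\bar p,\bar W)$.

(b) Consider the family $x_\la=a'\la$, $m_\la=m'$. Along it, $h$ and its first derivatives vanish at $(a',m')=(a,m_*)$. Indeed, along this family $g$ is the value per cell of $G+p|\T|$ for a periodic $\sG$-invariant density. So $g\ge0$ by the definition of $p$, and $g=0$ at $(a,m_*)$. On the other hand, with $\tilde m=\bar mm'/m_*$,
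\[\bar g=\tfrac12\tilde m^2\big(1+z\bar W(a'/a)\big)-\tilde m+\bar pv(a'/a)^d .\]
This vanishes to first order at $(a,m_*)$, by (H2) and the definitions of $\bar m$ and $\bar p$.

\medskip
\noindent\emph{Step 3: cancellation of the linear terms.} The differential of $h$ at the reference point vanishes on infinitesimal rigid motions. By Lemma \ref{rig}(2), it is therefore a linear combination of the variations of the masses and of the edge lengths $l_e$ of $P$. With (a) and (b), Taylor's formula gives at each inner site
\begin{equation}\label{lin}
h=\sum_e\kappa_e(l_e-a)+\sum_{\la\in P}\kappa'_\la(m_\la-m_*)+o(1)\,q_i^2 .
\end{equation}
The coefficients are $o(1)$ and do not depend on $i$. Averaging over $\sG$, we may take them $\sG$-invariant, so that \eqref{lin} does not depend on the chart. By (b),
\[\sum_e\kappa_e=0,\qquad\sum_\la\kappa'_\la=0 .\]
Let $K_\la$ be the sum of $\kappa_e$ over the edges of $P$ parallel to $\la\in\La_1$. Since $\sG$ is transitive on $\La_1$, all the $K_\la$ are equal. Their sum is zero, so each of them is zero.

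Now sum \eqref{lin} over the inner sites. Consider a pair of neighbouring centres such that all centres within distance $15$ of it are inner. Use one chart to label all the patches that contain this pair. Its length then has total coefficient $K_\la=0$, where $\la$ is its direction in that chart. In the same way, the mass at such a centre has total coefficient $\sum_\la\kappa'_\la=0$. By \eqref{count}, only $Cb$ other lengths and masses occur, and each contributes $o(1)$. Hence $\sum_{i\text{ inner}}h\ge-o(1)\mathcal N$. With \eqref{s1} and Step 2,
\begin{equation}\label{s3}
G(\rho)+p|\T|\ge\cE(\om)-o(1)\,\mathcal N .
\end{equation}

\noindent\emph{Step 4: the zero temperature bound.} By Lemmas \ref{mass}--\ref{shape}, $\Delta(x/a;\om)\ge\Delta(x;\rho)-o(1)$ uniformly in $x$. So \eqref{peierls}, applied with $\de/2$, gives $\cE(\om)\ge cb$.

Let $i$ be inner. In $B(x_i/a,25)$ the measure $\om$ consists of atoms more than $1-\ep$ apart. By Lemma \ref{merge}, $\om'=\om$ in $B(x_i/a,20)$. The deviations $t_j$ of $\om'$ at the sites $j$ of the patch are therefore deterministic. They bound the deviations of the edge lengths and masses, so $q_i\le C\sum_jt_j$ by Lemma \ref{rig}(2). Now \eqref{sep} gives
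\[\cE(\om)=\E\,\cE(\om')\ge c\sum_{i\text{ inner}}q_i^2 .\]
Thus $\cE(\om)\ge c\mathcal N$, with $c$ independent of $\eta$. For small $\eta$, \eqref{s3} finishes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

Fix $\eta_0$ and $T_0$ so small that the preceding results hold for $\|W-\bar W\|_{C^3}\le\eta_0$ and $T\le T_0$.

Let $\rho$ minimize $G$ on an arbitrary torus. It is a solution on a finite cover with long periods, so Proposition \ref{key} applies there. Hence
\begin{equation}\label{Gp}
G+p|\T|\ge0\qquad\text{for every density on every torus.}
\end{equation}
Suppose that equality holds for $\rho$. Then $\rho$ is a minimizer, and $\mathcal N=0$. So $Z$ is empty, every site is inner, $q_i=0$, and $D_i=0$ by Lemma \ref{shape}. The centres then form an isometric copy of $a\La$, and every cell has mass $m_*$ and shape $\nu_*$. Thus $\rho=\rho_*\circ Q$. The converse is clear.

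In particular, $\rho_*$ is unique up to isometries, and its mean $\varrho(T)$ is well defined. This mean is continuous on $(0,T_0]$. Indeed, if $T_n\to T>0$, the minimizers at $T_n$ are bounded in $C^1$ by \eqref{EL}, and their limit points are minimizers at $T$. The function $\varrho$ is bounded and bounded away from zero. So $\varrho(T)/T$ takes every value $\al\ge\al_0$, where $\al_0$ can be chosen independently of $W$.

Given $\al\ge\al_0$, choose $T$ with $\varrho(T)/T=\al$. Put $\varrho=\varrho(T)$, $f_\al=\rho_*/\varrho$ and $a_\al=a$. For $f$ of mean one,
\[G(\varrho f)=T\varrho\,F_\al(f)+\big(T\varrho(\log\varrho-1)-\varrho\big)|\T| .\]
So (2) follows from \eqref{Gp} and its case of equality. Lemma \ref{ref} gives (1), since every period of $\rho_*$ preserves its set of centres.

To prove (3), let $f$ be a minimizer and put $\rho=\varrho f$. Then $\rho$ solves \eqref{EL} for some $\mu$. Multiply that equation by $\rho$, integrate, and compare $\rho$ with the constant density. This gives
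\[\mu\varrho|\T|=2\Big(T\int\rho\log\rho+\frac12\<\rho,\rho\>_W\Big)-T\int\rho\log\rho\le\Big(2T\varrho\log\varrho+\varrho^2\int W+1\Big)|\T| .\]
Since $\varrho=\bar\varrho+o(1)$, we get $\mu\le\mu_0$. So $\rho$ is a solution.

Choose $d$ points of $a\La$ within a bounded distance of the $d$ basic periods of $\T$. Let $A=\mathrm{Id}+O(1/L)$ be the linear map that sends these points to those periods. Then $\rho_*\circ A^{-1}$ is a density on $\T$ with mean $\varrho$. Its value of $G+p|\T|$ per unit volume is a $C^2$ function of $A$. This function is nonnegative by \eqref{Gp} and vanishes at $A=\mathrm{Id}$, so it is $O(L^{-2})$. By minimality, Proposition \ref{key} and Lemma \ref{shape},
\[b+\sum_{i\text{ inner}}(q_i^2+D_i^2)\le CL^{d-2},\]
where constants may now depend on $\al$ and $W$.

Let $t'>0$. Outside a set of $x$ of volume $C(R,t')L^{d-2}$, the ball $B(x,R+2)$ is covered by inner cells with $q_i+D_i\le t'$. On such a cell $\|\nu_i-\nu_*\|_{L^1}\le t'/\sqrt T$. Since $\rho_*$ is Lipschitz, $\rho$ is within $Ct'$ of a rigid copy of $\rho_*$ in $L^1(C_i)$. The isometries of neighbouring cells agree up to $Ct'$ and a symmetry of $\rho_*$, because their patches overlap. So one isometry serves on all of $B(x,R)$, with error $C(R)t'$. Taking $t'$ small proves (3). \qed

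\section{Appendix: proofs of auxiliary lemmas}

The first assertion of the next lemma is classical, see \cite{FTo}.

\begin{lem}\label{vor}
In a planar set whose points are at least $1$ apart, every Voronoi cell has area at least $v=\sqrt3/2$. Moreover, for each $\de>0$ there is $\sigma>0$ with the following property. Suppose that the points are at least $1-\sigma$ apart and that the cell of $x$ has area at most $(1+\sigma)v$. Then $x$ has exactly six neighbours within distance $1.1$. They are within $\de$ of a regular unit hexagon centred at $x$, and they determine the cell.
\end{lem}
\begin{proof}
Let $B$ be the open disc of radius $1/\sqrt3$ about $x$. The bisector between $x$ and another point cuts from $B$ a cap, possibly empty, of half-angle $\varphi_j\le\pi/6$. These caps are disjoint. Indeed, a common point of two caps would be at distance less than $1/\sqrt3$ from three points of the set, and two of those would be less than $1$ apart. Hence $\sum_j\varphi_j\le\pi$.

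The area $\frac13(\varphi-\sin\varphi\cos\varphi)$ of a cap is strictly convex in $\varphi$ and vanishes at $0$. So the total area removed from $B$ is largest exactly for six caps with $\varphi_j=\pi/6$. This leaves the regular hexagon of area $v$. In that case $x$ has six neighbours at distance $1$, and all other points are at distance at least $\sqrt3$ from $x$. The second assertion follows by compactness.
\end{proof}

\begin{lem}\label{rig}
{\rm(1)} Let $X\neq\emptyset$ be a set whose points are at least $0.9$ apart. Suppose that, for each $x\in X$, the vectors from $x$ to the points of $X$ at distance $1$ form a set $O_x\La_1$ with $O_x\in O(d)$. Then $X$ is an isometric copy of $\La$.

{\rm(2)} A displacement $(\phi_\la)_{\la\in P}$ that preserves all edge lengths to first order is an infinitesimal rigid motion. Consequently, if $(x_\la)_{\la\in P}$ is close enough to an isometric copy of $P$ and has edge lengths $l_e$, then
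\[\min_Q\max_{\la\in P}|x_\la-Q\la|\le C\sum_e|l_e-1| .\]
\end{lem}
\begin{proof}
(1) Let $x'=x+\la$ with $\la\in O_x\La_1$. Consider the vector $-\la$ and the vectors $\la'-\la$, where $\la'\in O_x\La_1$ and $\la'\cdot\la=\frac12$. They are unit vectors from $x'$ to points of $X$, and they generate $O_x\La$. Hence $O_x\La\subset O_{x'}\La$. The two lattices have the same covolume, so they are equal. By induction $X\supset x+O_x\La$. Every point of $\R^d$ is within $1/\sqrt2$ of this set, so $X$ has no other points.

(2) Simplices and the regular octahedron are infinitesimally rigid. So $\phi$ is an infinitesimal rigid motion on each Delaunay cell that meets $B_{10}$. Two such motions agree if their cells share a facet. Any two of these cells are joined by a chain of such cells in which consecutive ones share a facet. This proves the first assertion.

For the second, choose $Q$ to minimize $\sum_\la|x_\la-Q\la|^2$, and put $\phi_\la=Q^{-1}x_\la-\la$. Then $\phi$ is orthogonal to the infinitesimal rigid motions. On that orthogonal complement the linearized length map is injective. The true changes of length differ from the linearized ones by $O(|\phi|^2)$, which is absorbed when $\phi$ is small.
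\end{proof}

\end{document}
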